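\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\title[Besicovitch's $1/2$-problem in metric spaces]{On Besicovitch's $1/2$-problem\\ and triangular excess in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sfd}{{\sf d}}
\newcommand{\sfD}{{\sf D}}
\newcommand{\X}{{\rm X}}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\HH}{\mathcal H^1}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

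\begin{document}

\begin{abstract}
We disprove the generalized Besicovitch $1/2$-conjecture: some finite-dimensional normed space contains a compact, purely unrectifiable set of finite length whose lower density is strictly greater than $1/2$ at every point. We also show that, in every complete metric space, the conjecture holds for sets that are asymptotically flat in the sense of the $\iota$-numbers of F\"assler and Violo. Both results can be read as testing whether the distance to an anchor point orders a set like a subset of the line.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A recurring theme in geometric measure theory is that the rectifiability of a set can be read off from the mass it gives to small balls. For sets of finite length, the sharp form of this principle is the subject of Besicovitch's $1/2$-problem. It has been studied in two settings:
\begin{enumerate}
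\item subsets of the \emph{Euclidean} plane, where the problem originated \cite{Be1,Be2}, and of Euclidean spaces of higher dimension;
\item subsets of arbitrary \emph{metric} spaces, following Preiss and Ti\v{s}er \cite{PT}.
\end{enumerate}
This note settles the conjecture in setting (2). The predicted threshold $1/2$ is wrong, already in a finite-dimensional normed space (Theorem \ref{t:main}), although it is right for sets that become flat at small scales (Theorem \ref{t:flat}). Our results do not decide the conjecture in setting (1).

\subsection{From the Euclidean plane to normed spaces}
Let $(\X,\sfd)$ be a complete metric space and let $E\subset\X$ be a Borel set with $\HH(E)<\infty$. The \emph{lower density} of $E$ at $x$ is
\[
\Theta_*(E,x):=\liminf_{r\to0}\frac{\HH(E\cap B_r(x))}{2r}.
\]
If $E$ is rectifiable, then this density equals $1$ almost everywhere on $E$, see \cite{Ki}. We denote by $\sigma_1(\X)$ the infimum of the numbers $\sigma$ such that every $E$ as above with $\Theta_*(E,x)>\sigma$ for $\HH$-a.e.\ $x\in E$ is rectifiable.

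For the Euclidean plane, Besicovitch showed that $1/2\le\sigma_1\le 3/4$, and he conjectured that the lower bound is the true value; see \cite{Be1,Be2,Di}. Preiss and Ti\v{s}er \cite{PT} proved that
\[
\sigma_1(\X)\le\frac{2+\sqrt{46}}{12}=0.7318\ldots
\]
for every metric space. The assertion that $\sigma_1(\X)\le1/2$ for every $\X$ is known as the \emph{generalized Besicovitch $1/2$-conjecture} (in dimension one). We show that it is false.

In the statement, $\ell_p^N$ is $\rr^N$ with the $p$-norm, which is used to define both balls and $\HH$. The symbol $\partial S$ stands for the largest \emph{triangular excess} of a triple in $S$, see \eqref{eq:excess}. It vanishes for subsets of a line.

\begin{thm}[Failure of the $1/2$-conjecture]\label{t:main}
For every integer $m\ge8$ there exist $N\in\mathbb N$, $r_0>0$ and a compact set $E\subset\ell_\infty^N$ such that
\begin{enumerate}
\item\label{i:main1} $0<\HH(E)<\infty$ and $E$ is purely unrectifiable,
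\item\label{i:main2} $\HH(E\cap B_r(x))\ge(1+2^{-10}m^{-3})\,r$ for all $x\in E$ and $0<r<r_0$,
\item\label{i:main3} $\partial(E\cap B_r(x))\le 15r/m$ for all $x\in E$ and $r>0$.
\end{enumerate}
The same holds in $\ell_p^N$ for all sufficiently large $p<\infty$. In particular, for some $N$,
\[
\sigma_1(\ell_\infty^N)\ge\tfrac12+2^{-20}.
\]
\end{thm}

We have not tried to optimize the constants. Since $\ell_p^N$ is smooth and uniformly convex for $1<p<\infty$, these two properties of the norm cannot suffice for a proof of the Euclidean conjecture.

\subsection{From triangular excess to density thresholds}
A quantitative version of Menger's embedding theorem \cite{Me} was proved by F\"assler and Violo \cite{FV}. They use the signed distance to a fixed anchor point as a coordinate. If the triangular excess is small, this coordinate is almost isometric, except on certain ``circular'' quadruples which admit no linear order. Anchor points also appear in both of our arguments.

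First, suppose that $x$ and $y$ are the closest points of two separated pieces of a set. If the distance to the anchor $y$ is a good coordinate near $x$, then balls around $x$ are one-sided and have density at most about $1/2$. This leads to the following result.

\begin{thm}[Density threshold for flat sets]\label{t:flat}
Let $(\X,\sfd)$ be a complete metric space, let $E\subset\X$ be a Borel set with $\HH(E)<\infty$, and let $0\le\delta<2/3$. Suppose that for $\HH$-a.e.\ $x\in E$,
\begin{equation}\label{eq:flat}
\limsup_{r\to0}\frac{\partial(E\cap B_r(x))}{r}\le\delta
\end{equation}
and $\Theta_*(E,x)>(1+\delta)/2$. Then $E$ is rectifiable.
\end{thm}

The supremum in \eqref{eq:flat} can be replaced by an average if $\delta=0$. Let
\[
\iota(x,r):=\inf_f\frac1{r^3}\int_{E\cap B_r(x)}\int_{E\cap B_r(x)}\big|\sfd(y,z)-|f(y)-f(z)|\big|\,d\HH(y)\,d\HH(z),
\]
where $f:E\cap B_r(x)\to\rr$ ranges over Borel functions. Up to normalization, this is the coefficient $\iota_{1,1}$ of \cite{FV}.

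\begin{cor}\label{c:iota}
Let $E$ be a Borel set of finite $\HH$ measure in a complete metric space. If $\Theta_*(E,x)>1/2$ and $\lim_{r\to0}\iota(x,r)=0$ for $\HH$-a.e.\ $x\in E$, then $E$ is rectifiable.
\end{cor}

Second, the same argument shows what a counterexample must do: near each of its ends, and at every scale, the coordinates given by different anchors have to disagree. We build a metric on a half-line in which two anchors $t,t'$, both to the left of two points $s<s'$, can disagree about which of $s,s'$ is closer. Every ball near the endpoint then contains a little more mass than any set whose diameter is the radius of that ball. The example is obtained by cutting the real line at all dyadic rationals and placing such an end on both sides of each cut.

Let $\sigma(\delta)$ be the optimal density threshold among all sets, in all complete metric spaces, that satisfy \eqref{eq:flat} almost everywhere. Theorem \ref{t:flat} and Theorem \ref{t:main} with $m=\lceil15/\delta\rceil$ give
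\[
\frac12+2^{-23}\delta^3\le\sigma(\delta)\le\frac12+\frac\delta2,\qquad 0<\delta<\frac23 .
\]
So no positive bound on the triangular excess restores the threshold $1/2$.

\subsection{Relation to previous work}
We mention only the results closest to ours, and refer to Mattila's survey \cite{Ma} for background.

\subsubsection{Bounds for the threshold.}
In the Euclidean plane, the bound of Preiss and Ti\v{s}er was improved by Schechter, and then to $7/10$ by De Lellis, Glaudo, Massaccesi and Vittone \cite{DGMV}, whose paper also recounts the history. Farag \cite{Fa} proved the planar conjecture under flatness assumptions. Theorem \ref{t:flat} is a metric result of the same kind. Its proof charges gaps to the mass lying outside a compact set, a scheme which is due to Besicovitch and was formalized in \cite{PT}. To our knowledge, no metric space with $\sigma_1(\X)>1/2$ was known before.

\subsubsection{Flatness in metric spaces.}
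Triangular excess has been used as a substitute for Jones' $\beta$-numbers by Hahlomaa \cite{Ha} and by David and Schul \cite{DS}, among others. In \cite{FV} it is compared with the $\iota$-numbers in order to characterize uniform $1$-rectifiability. Density thresholds are not considered there. Our Lemma \ref{l:four} is a variant of the $4$-points lemma of \cite{FV}.

\subsubsection{Constructions and embeddings.}
Le Donne, Li and Rajala \cite{LLR} also modify a metric at all scales and locations, for a different purpose. To pass from an abstract space to $\ell_\infty^N$ we use Assouad's scheme \cite{As}, whose almost isometric form for snowflaked metrics appears in \cite{HM}. We combine it with chain distances in which short steps cost nothing. Related devices are used for purely unrectifiable spaces in \cite{Ba,AGPP}.

\smallskip

\textbf{Structure of the paper.} Section \ref{s:prelim} fixes notation and states the background results. Theorem \ref{t:flat} and Corollary \ref{c:iota} are proved in Section \ref{s:flat}. Section \ref{s:example} contains the counterexample and can be read independently of Section \ref{s:flat}. Appendix \ref{s:app} proves the facts on uniformly disconnected spaces that are needed in Section \ref{s:example}.

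\section{Preliminaries}\label{s:prelim}

\textbf{Notation.} Open and closed balls are denoted by $B_r(x)$ and $\overline B_r(x)$. We write $a_+=\max\{a,0\}$, and $|A|$ for the Lebesgue outer measure of $A\subset\rr$. The measure $\HH$ is defined using sums of diameters. A \emph{chain} is a finite sequence of points, and its \emph{steps} are the pairs of consecutive points.

The triangular excess $\partial\{x,y,z\}$ is the sum of the two smaller distances among $x,y,z$ minus the largest one. Equivalently, it is the minimum of $\sfd(x,y)+\sfd(y,z)-\sfd(x,z)$ over all orderings of the three points. We set
\begin{equation}\label{eq:excess}
\partial S:=\sup_{x,y,z\in S}\partial\{x,y,z\}.
\end{equation}
If the three distances in a triple are changed, the excess changes by at most the sum of the three changes. In particular, for every real-valued function $f$,
\begin{equation}\label{eq:excess-f}
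\partial\{z_1,z_2,z_3\}\le\sum_{i<j}\big|\sfd(z_i,z_j)-|f(z_i)-f(z_j)|\big|.
\end{equation}

\subsection{Rectifiability and densities}
A set is \emph{rectifiable} if, up to an $\HH$-null set, it is covered by countably many Lipschitz images of subsets of $\rr$. It is \emph{purely unrectifiable} if it meets each such image in an $\HH$-null set. A Borel set of finite $\HH$ measure that is not rectifiable contains a purely unrectifiable Borel set of positive measure. We will use the following density theorems.

\begin{lemma}[{\cite[2.10.18--2.10.19]{Fe}}]\label{l:density}
Let $E$ be a Borel set in a metric space with $\HH(E)<\infty$, and let $\mu:=\HH\lfloor_E$.
\begin{enumerate}[label=\roman*)]
\item For $\mu$-a.e.\ $x$ and every $\tau>0$ there is $r_0>0$ such that $\mu(S)\le(1+\tau)\diam S$ for all Borel sets $S\ni x$ with $\diam S<r_0$.
\item If $F\subset E$ is Borel, then $\mu(B_r(x)\setminus F)/r\to0$ as $r\to0$, for $\mu$-a.e.\ $x\in F$.
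\end{enumerate}
\end{lemma}

\subsection{Uniformly disconnected spaces}
A metric space is \emph{doubling} if every ball can be covered by a bounded number of balls of half the radius.

\begin{definition}[\cite{DSe}]
A metric space is \emph{uniformly disconnected} with constant $K\ge1$ if, for every $v>0$, the endpoints of every chain with steps of length at most $v$ are at distance at most $Kv$.
\end{definition}

\begin{proposition}\label{p:ud}
Let $(E,\sfd)$ be a compact, doubling and uniformly disconnected metric space. Then $E$ is purely unrectifiable. Moreover, for every $\eps>0$ there exist $N\in\mathbb N$ and $\Phi:E\to\ell_\infty^N$ such that
\[
(1-\eps)\sfd(x,y)\le\|\Phi(x)-\Phi(y)\|_\infty\le(1+\eps)\sfd(x,y),\qquad x,y\in E.
\]
\end{proposition}

We postpone the proof to Appendix \ref{s:app}.

\section{Sets with small triangular excess}\label{s:flat}

\subsection{One-sided balls}
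In the next lemma the anchor is $y$. The first alternative in the proof is the circular configuration of \cite{FV}.

\begin{lemma}[Four points near a gap]\label{l:four}
Let $x,y$ be points of a metric space with $\rho:=\sfd(x,y)>0$, and let $S\subset\overline B_\rho(x)$ satisfy $\dist(y,S)\ge\rho$. If $\beta:=\partial(S\cup\{x,y\})<2\rho/3$, then $\diam S\le\rho+\beta$.
\end{lemma}

\begin{proof}
For $z\in S$, the largest distance in $\{x,y,z\}$ is $\sfd(y,z)$. Hence
\[
\sfd(y,z)\ge\rho+\sfd(x,z)-\beta .
\]
Let $z,z'\in S$. If $\sfd(z,z')$ were the largest distance in $\{y,z,z'\}$, we would get
\[
\sfd(z,z')\ge\sfd(y,z)+\sfd(y,z')-\beta\ge2\rho+\sfd(z,z')-3\beta,
\]
which is impossible. So we may assume that the largest distance is $\sfd(y,z')$. Then
\[
\sfd(z,z')\le\sfd(y,z')-\sfd(y,z)+\beta\le2\rho-\rho+\beta.\qedhere
\]
\end{proof}

\subsection{Construction of a rectifiable piece}

\begin{proof}[Proof of Theorem \ref{t:flat}]
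Let $\mu:=\HH\lfloor_E$ and suppose that $E$ is not rectifiable. By the assumptions and Lemma \ref{l:density}, there exist $\delta'\in(\delta,2/3)$, $\tau\in(0,1/2)$, $r_0>0$ and a compact, purely unrectifiable set $F\subset E$ with $\mu(F)>0$, such that for all $x\in F$ and $0<r<r_0$,
\begin{gather}
\mu(B_r(x))\ge(1+\delta'+4\tau)r,\qquad \partial(E\cap B_r(x))\le\delta'r,\label{eq:F1}\\
\mu(S)\le(1+\tau)\diam S\quad\text{for Borel sets $S\ni x$ with }\diam S<r_0.\label{eq:F2}
\end{gather}
Indeed, for fixed parameters these conditions define a closed set of points $x$, and countably many choices of the parameters cover almost all of $E$. Since $\mu$ is a finite Borel measure on the complete separable space $\overline E$, it is inner regular with respect to compact sets.

By Lemma \ref{l:density} we can fix $x_0\in F$ and $0<R<r_0/10$ with
\[
\mu(B_{5R}(x_0)\setminus F)\le\tau R/100 .
\]
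Call $B_r(x)$ \emph{heavy} if $x\in F\cap B_R(x_0)$, $r\le4R$ and $\mu(B_r(x)\setminus F)\ge\tau r$. The $5r$-covering theorem gives countably many disjoint heavy balls $B_i=B_{r_i}(x_i)$ such that every heavy ball lies in some $5B_i$. They satisfy
\begin{equation}\label{eq:radii}
\sum_ir_i\le R/100 .
\end{equation}
For $0<s<R$, call a chain in $F$ \emph{$s$-admissible} if it starts at $x_0$ and each of its steps either has length at most $s$ or has both ends in the same ball $5B_i$.

\smallskip
\noindent\textbf{Step 1:} \emph{some $s$-admissible chain ends outside $B_{R/2}(x_0)$.}

Otherwise, the set $G$ of endpoints of $s$-admissible chains lies in $B_{R/2}(x_0)$. The sets $G$ and $F\setminus G$ are at distance at least $s$, so both are compact. By \eqref{eq:F1} and \eqref{eq:F2},
\[
\mu(G)\le(1+\tau)R<\mu(F\cap B_{2R}(x_0)).
\]
Hence $F\setminus G$ meets $B_{2R}(x_0)$. Let $x\in G$ and $y\in F\setminus G$ be a closest pair, so that $\rho:=\sfd(x,y)<2R$.

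The set $S:=F\cap B_\rho(x)$ is contained in $G$, and thus $\dist(y,S)\ge\rho$. Letting $r\downarrow\rho$ in \eqref{eq:F1} gives $\partial(S\cup\{x,y\})\le\delta'\rho$. By Lemma \ref{l:four} and \eqref{eq:F2},
\[
\mu(S)\le(1+\tau)(1+\delta')\rho\le(1+\delta'+2\tau)\rho .
\]
Comparing with \eqref{eq:F1}, we find $\mu(B_\rho(x)\setminus F)\ge2\tau\rho$. So $B_{2\rho}(x)$ is heavy, and $x,y$ lie in a common ball $5B_i$. This gives $y\in G$, a contradiction.

\smallskip
\noindent\textbf{Step 2:} \emph{passing to the limit.}

Among the chains from Step 1, take one, $z_0,\dots,z_k$, with the fewest steps. Then each ball $5B_i$ contains both ends of at most one step, and non-consecutive points are more than $s$ apart. The balls $B_{s/2}(z_{2j})$ are therefore disjoint and have measure at least $s/2$. It follows that $ks\le4\mu(E)$, and the total length of the chain is at most $4\mu(E)+R/10$.

Embed $F$ isometrically in a Banach space and join consecutive points by segments. The resulting polygonal curves have uniformly bounded length and lie in the closed convex hull of $F$, which is compact. They also lie within distance $s$ of
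\[
F':=F\cup\bigcup_i\overline B_{5r_i}(x_i),
\]
where the balls are now taken in the Banach space. The set $F'$ is closed, because $x_i\in F$ and the radii are summable.

Letting $s\to0$ and using the Arzel\`a--Ascoli theorem, we obtain a Lipschitz curve $\Gamma\subset F'$ from $x_0$ to a point at distance at least $R/2$ from $x_0$. The $1$-Lipschitz function $\|\cdot-x_0\|$ maps $\Gamma$ onto a set containing $[0,R/2]$. By \eqref{eq:radii}, it maps the union of the balls into a set of measure at most $R/10$. Hence $\HH(F\cap\Gamma)\ge2R/5$, which contradicts the pure unrectifiability of $F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:iota}]
Let $\mu:=\HH\lfloor_E$. For $r_0>0$, let $F$ be the Borel set of points $y\in E$ with $\mu(B_r(y))\ge r$ for all $r<r_0$. Countably many such sets cover almost all of $E$, so it suffices to prove that $F$ is rectifiable.

Let $r<r_0$ and suppose that $y_1,y_2,y_3\in F\cap B_r(x)$ have excess $e>0$; note that $e\le2r$. The balls $B_{e/12}(y_i)$ lie in $B_{2r}(x)$ and have measure at least $e/12$. Every triple with one point in each of them has excess at least $e/2$. Averaging \eqref{eq:excess-f} over these triples and taking the infimum over $f$ gives
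\[
\frac e2\le3\Big(\frac{12}e\Big)^2(2r)^3\,\iota(x,2r).
\]
Thus $\partial(F\cap B_r(x))/r\to0$ for a.e.\ $x\in F$. By Lemma \ref{l:density}, $\Theta_*(F,x)=\Theta_*(E,x)>1/2$ for a.e.\ $x\in F$. Now apply Theorem \ref{t:flat} to $F$ with $\delta=0$.
\end{proof}

\section{Construction of the counterexample}\label{s:example}

Throughout this section we fix an integer $m\ge8$ and set
\[
\lambda:=\frac m{m-1}\le\frac87,\qquad\eta:=\frac1{512\,m^3}.
\]
Theorem \ref{t:main} will follow from the next statement.

\begin{proposition}[A metric on the line]\label{p:line}
For every $0<\eps\le1/(50m)$ there exist a metric $\sfd$ on $\rr$ and $c>0$ with the following properties.
\begin{enumerate}[label=\roman*)]
\item\label{it:size} $|s-t|\le2\sfd(s,t)$ for all $s,t$. For $n\ge0$ and $i\in\zz$, the interval $[i2^{-n},(i+1)2^{-n})$ has $\sfd$-diameter at most $2^{1-n}$.
\item\label{it:gap} If $s<i2^{-n}\le t$ with $n\ge0$ and $i\in\zz$, then $\sfd(s,t)\ge c2^{-n}$.
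\item\label{it:straight} $|A|\le(1+2\eps)\diam_{\sfd}A$ for every $A\subset\rr$.
\item\label{it:ball} Every closed $\sfd$-ball $B$ of radius $r$ satisfies $|B|\ge(1-4\eps)(1+\eta)r$.
\item\label{it:flat} Every closed $\sfd$-ball $B$ of radius $r$ satisfies $\partial B\le14r/m$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main} using Proposition \ref{p:line}]
Let $E_0$ be the completion of $([0,1),\sfd)$. By \ref{it:size}, the closures of the dyadic intervals of length $2^{-n}$ cover $E_0$ and have diameter at most $2^{1-n}$. Moreover, a ball of radius $2^{-n}$ meets only a bounded number of them. Hence $E_0$ is compact and doubling, and $\HH(E_0)\le2$.

Given $s<t$ in $[0,1)$, let $n\ge1$ be minimal such that $(s,t]$ contains a multiple of $2^{-n}$. Then $\sfd(s,t)\le2^{2-n}$ by \ref{it:size}. By \ref{it:gap}, every chain from $s$ to $t$ has a step of length at least $c2^{-n}\ge c\,\sfd(s,t)/4$. So $([0,1),\sfd)$ is uniformly disconnected, and by approximation so is $E_0$. Proposition \ref{p:ud} shows that $E_0$ is purely unrectifiable.

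Applying \ref{it:straight} to the members of a cover, we see that $\HH(A)\ge|A|/(1+2\eps)$ for all $A\subset[0,1)$. By \ref{it:gap}, a $\sfd$-ball of radius less than $c$ with center in $[0,1)$ is contained in $[0,1)$. Approximating points of $E_0$ by points of $[0,1)$, we deduce from \ref{it:ball} and \ref{it:flat} that for every $x\in E_0$,
\begin{align*}
\HH(E_0\cap B_r(x))&\ge\frac{1-4\eps}{1+2\eps}(1+\eta)r&&\text{if }0<r<c,\\
\partial(E_0\cap B_r(x))&\le14r/m&&\text{if }r>0.
\end{align*}

Let $\Phi$ be the embedding from Proposition \ref{p:ud}, with the same $\eps$, and put $E:=\Phi(E_0)$. Property \eqref{i:main1} is invariant under bi-Lipschitz maps. For $x\in E$ we have
\begin{align*}
\HH(E\cap B_r(x))&\ge\frac{1-\eps}{1+\eps}\cdot\frac{1-4\eps}{1+2\eps}(1+\eta)r&&\text{if }0<r<c,\\
\partial(E\cap B_r(x))&\le\Big(\frac{14}m+6\eps\Big)\frac r{1-\eps}&&\text{if }r>0.
\end{align*}
Since $\eta/2=2^{-10}m^{-3}$, these bounds give \eqref{i:main2} and \eqref{i:main3} when $\eps$ is small enough.

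Finally, choose $\Phi$ with $\eps/2$ in place of $\eps$. As $\|\cdot\|_\infty\le\|\cdot\|_p\le N^{1/p}\|\cdot\|_\infty$, the same argument then applies in $\ell_p^N$ for all large $p$.
\end{proof}

It remains to prove Proposition \ref{p:line}. We first construct one end, then one gap, and then gaps at all scales.

\subsection{A half-line with incompatible anchors}
For $n\in\zz$ let
\[
w_n:=\frac{2^n}{256\,m^2},\qquad h_n:=8w_n .
\]
Divide $[2^n,2^{n+1})$ into $256m^2$ half-open intervals of length $w_n$. Label them periodically from left to right by $1,\dots,8m$, and let $P_{n,j}$ be the union of those with label $j$.

Divide $[2^n/(2m),2^n/m)$ into $8m$ half-open intervals $W_{n,1},\dots,W_{n,8m}$ of length $2h_n$, and let $x_{n,j}$ be the midpoint of $W_{n,j}$. Each of the two families $\{P_{n,j}\}$ and $\{W_{n,j}\}$ is a partition of $(0,\infty)$. The point $x_{n,j}$ will serve as the anchor for the points of $P_{n,j}$.

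For $u\in P_{n,j}$ we define functions on $\rr$ by
\[
p_u(s):=\big(u-h_n-\lambda|s-u|\big)_+,\qquad q_u(s):=\big(h_n-\lambda|s-x_{n,j}|\big)_+,\qquad f_u:=p_u-q_u .
\]
The function $q_u$ vanishes outside $W_{n,j}$. Since $1/\lambda=1-1/m$, the function $p_u$ vanishes outside $(u/m,2u)$. These two sets are disjoint. Therefore $f_u$ is $\lambda$-Lipschitz, vanishes outside $(0,2u)$, and takes values in $[-h_n,u-h_n]$. We also record that
\begin{equation}\label{eq:pq}
u-\lambda|s-u|\le s,\qquad p_u(s)\le s,\qquad q_u(s)\le\frac s{128},\qquad s\ge0.
\end{equation}
For the last inequality, note that $s\ge16mh_n$ on $W_{n,j}$.

The following two lemmas are the core of the construction. The first one says that a single function $f_u$ bounds the measure of a set by its diameter.

\begin{lemma}[Sets are not too heavy]\label{l:upper}
Let $A\subset[0,\infty)$ be bounded, with $u:=\sup A>0$. Then $|A|\le\diam f_u(A)$.
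\end{lemma}

\begin{proof}
Let $u\in P_{n,j}$ and $\rho:=\diam f_u(A)$. We may assume that $\rho<u$. By continuity, every $t\in A$ satisfies
\[
f_u(t)\ge f_u(u)-\rho=u-h_n-\rho .
\]
If $\rho<u-h_n$, then $f_u>0$ on $A$. The inequality then reads $\lambda(u-t)\le\rho$, and so $|A|\le\rho$.

If $u-h_n\le\rho<u$, consider the interval $\{t:\lambda|t-x_{n,j}|<u-\rho\}$, which lies in $W_{n,j}\subset[0,u]$. On it we have $f_u=-q_u<u-h_n-\rho$, so it is disjoint from $A$. Its length is $2(u-\rho)/\lambda\ge u-\rho$. Again $|A|\le\rho$.
\end{proof}

The second lemma says that all the functions $f_u$ together still leave large balls. The reason is that a given point $t$ lies in only one interval $W_{n,j}$, and the corresponding set $P_{n,j}$ is sparse.

\begin{lemma}[Balls are heavy]\label{l:lower}
Let $r\in[2^n,2^{n+1})$ and $0\le t\le r/2$. There is an interval $J\subset[r,r+7w_n]$ with $|J|\ge\eta r$ such that
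\[
|f_u(s)-f_u(t)|\le r\qquad\text{for all }u>0\text{ and all }s\in[0,r]\cup J .
\]
\end{lemma}

\begin{proof}
Write $w:=w_n$. If $t\in W_{n',j}$, let $P:=P_{n',j}$. If $t=0$, let $P:=\emptyset$. Take $0\le s\le r+7w$, so that $s\le2r$, and take $u>0$. By \eqref{eq:pq},
\[
f_u(t)-f_u(s)\le p_u(t)+q_u(s)\le\frac r2+\frac r{64}\le r .
\]

Suppose now that $f_u(s)-f_u(t)>r$. Then $p_u(s)+q_u(t)>r$. Since $q_u(t)\le t<r$, we must have $p_u(s)>0$. With $k$ defined by $u\in[2^k,2^{k+1})$, this gives
\begin{equation}\label{eq:violate}
u-\lambda|s-u|-h_k+q_u(t)>r .
\end{equation}
As $q_u(t)\le h_k$, it follows that
\begin{equation}\label{eq:violate2}
\lambda|s-u|<u-r .
\end{equation}
In particular $u>r$, and so $h_k\ge h_n=8w$. If $q_u(t)=0$, then \eqref{eq:pq} and \eqref{eq:violate} would give $s>r+8w$, which is false. Hence $q_u(t)>0$, and therefore $u\in P$.

Put $y:=u-r$. Inequality \eqref{eq:violate2} implies $s-r\in(y/m,2y)$, and in particular $s>r$. It thus suffices to find an interval $J'\subset[0,7w]$ of length at least $w/m$ which avoids
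\[
(y/m,2y)\qquad\text{for all }y\in Y:=(P-r)\cap(0,\infty).
\]
Indeed, $w/m\ge\eta r$, so that $J:=r+J'$ will be as required.

If $Y\subset[w,\infty)$, we take $J'=[0,w/m]$. Otherwise $P$ contains a point $u_0\in(r,r+w)$, and so $n'\in\{n,n+1\}$. The components of $P$ then have length at most $2w$, and their mutual distances are at least $(8m-1)w>7mw$. Consequently:
\begin{itemize}
\item the components to the left of the one containing $u_0$ lie below $r$;
\item the component containing $u_0$ contributes only values $y<3w$;
\item the components to its right contribute only values $y>7mw$.
\end{itemize}
So each interval $(y/m,2y)$ with $y\in Y$ is contained in $(0,6w)$ or in $(7w,\infty)$. We take $J'=[6w,7w]$.
\end{proof}

\subsection{A line with one gap}
We now place one end on each side of the origin. Define an increasing map $\varphi:\rr\to\rr$ by
\[
\varphi(s):=\begin{cases}
1-\lambda^{-2}(1-s)&\text{if }0\le s\le1,\\
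-1+\lambda^{-2}(1+s)&\text{if }-1\le s<0,\\
s&\text{if }|s|>1.
\end{cases}
\]
It maps $[-1,1]$ into itself, satisfies $|\varphi(s)|\ge|s|$, and jumps by $2(1-\lambda^{-2})$ at the origin. Let $\mathcal F$ be the family of all functions $s\mapsto f_u(s)$ and $s\mapsto f_u(-s)$ with $0<u\le2$. They vanish outside $(-4,4)$ and have oscillation at most $2$. We set
\begin{equation}\label{eq:D}
\sfD(s,t):=\max\Big\{\lambda|\varphi(s)-\varphi(t)|,\ \sup_{f\in\mathcal F}|f(s)-f(t)|\Big\}.
\end{equation}
This is a metric on $\rr$, and $\sfD(-s,-t)=\sfD(s,t)$ for $s,t\ne0$. Let
\[
g:=2(\lambda-\lambda^{-1})\le\frac{15}{28},
\]
and let $\chi(s,t)$ be $1$ if exactly one of $s,t$ is negative, and $0$ otherwise.

\begin{lemma}[The model gap]\label{l:model}
The metric $\sfD$ has the following properties.
\begin{enumerate}[label=\alph*)]
\item\label{m:bounds} $\lambda^{-1}|s-t|\le\sfD(s,t)-g\chi(s,t)\le\lambda|s-t|$.
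\item\label{m:local} $\sfD(s,t)=\lambda|s-t|$ whenever $|s-t|\le\frac12\max\{|s|,|t|\}$.
\item\label{m:straight} $|A|\le\diam_{\sfD}A$ for every bounded $A\subset\rr$.
\item\label{m:ball} Every closed $\sfD$-ball of radius $r$ has measure at least $(1+\eta)r$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{m:bounds} The function $\lambda\varphi$ has slopes $\lambda^{-1}$ and $\lambda$, and a single jump of size $g$. The functions in $\mathcal F$ are $\lambda$-Lipschitz.

\ref{m:local} By symmetry, assume that $s/2\le t<s$. The upper bound follows from \ref{m:bounds}. If $s>2$, then $t>1$, and the first term in \eqref{eq:D} equals $\lambda(s-t)$. If $s\le2$ and $s\in[2^n,2^{n+1})$, then $\lambda(s-t)\le4s/7<s-h_n$. Hence $f_s(s)-f_s(t)=\lambda(s-t)$.

\ref{m:straight} If $t<0\le s$, then $\sfD(s,t)\ge\varphi(s)-\varphi(t)\ge s-t$. So if $A$ meets both $(-\infty,0)$ and $[0,\infty)$, then $\diam_{\sfD}A\ge\sup A-\inf A$. By symmetry, it remains to consider $A\subset[0,\infty)$ with $\sup A>0$.

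If $\sup A\le2$, we apply Lemma \ref{l:upper}. If $\sup A>2$, it suffices to check that $\sfD(s,t)\ge s-t$ whenever $0\le t<s$ and $s\ge2$. This is clear for $t\ge1$. For $t<1$,
\[
\lambda(\varphi(s)-\varphi(t))-(s-t)=(\lambda-1)\Big(s-1-\frac{1-t}\lambda\Big)\ge0 .
\]

\ref{m:ball} We may assume that the center $t$ is nonnegative, and we distinguish three cases.

\smallskip
\noindent\textbf{Case 1:} $r\ge3/4$. Then $g\le5r/7$. By \ref{m:bounds}, the ball contains $[t-(r-g)/\lambda,\,t+r/\lambda]$. This interval has length $(2r-g)/\lambda\ge9r/8$.

\smallskip
\noindent\textbf{Case 2:} $t\ge r/2$. By \ref{m:bounds}, the ball contains $[t-r/2,\,t+r/\lambda]$, which has length at least $11r/8$.

\smallskip
\noindent\textbf{Case 3:} $r<3/4$ and $t<r/2$. Let $n$ and $J$ be as in Lemma \ref{l:lower}, and let $s\in[0,r]\cup J$. Then $|f(s)-f(t)|\le r$ for all $f\in\mathcal F$. Moreover, $s$ and $t$ lie in $[0,r+7w_n]$, and $r+7w_n\le\lambda r<1$. Hence
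\[
\lambda|\varphi(s)-\varphi(t)|=\lambda^{-1}|s-t|\le r .
\]
So the ball contains $[0,r]\cup J$, which has measure at least $(1+\eta)r$.
\end{proof}

\subsection{Gaps at all scales}

\begin{proof}[Proof of Proposition \ref{p:line}]
Let $C_0:=\zz$ and $C_n:=2^{-n}\zz\setminus2^{1-n}\zz$ for $n\ge1$. For $n\ge-1$ put
\[
\ell_n:=2^{-n-3},\qquad a_n:=2^{-n-6}\eps .
\]
For $z\in C_n$ let $U_z:=[z-4a_n,z+4a_n]$. These intervals have length at most $\ell_n$, and they are pairwise disjoint for fixed $n$. Define the rescaled metrics
\[
\sfD_z(s,t):=a_n\,\sfD\Big(\frac{s-z}{a_n},\frac{t-z}{a_n}\Big),\qquad z\in C_n .
\]
We call the metrics $\sfD_z$, and also the metric $\lambda|s-t|$, \emph{models}. Statements \ref{m:straight} and \ref{m:ball} of Lemma \ref{l:model} hold for every model, and every model is at least $\lambda^{-1}|s-t|$.

Define an increasing map $\varphi_n:\rr\to\rr$ by
\[
\varphi_n(s):=z+a_n\varphi\Big(\frac{s-z}{a_n}\Big)\quad\text{if }s\in U_z,\ z\in C_n,
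\]
and $\varphi_n(s):=s$ elsewhere. Let $\mathcal F_n$ consist of the functions $s\mapsto a_nf((s-z)/a_n)$ with $f\in\mathcal F$ and $z\in C_n$. Starting from $\sfd_{-1}(s,t):=\lambda|s-t|$, we define metrics recursively by
\begin{equation}\label{eq:dn}
\sfd_n(s,t):=\max\Big\{\sfd_{n-1}(\varphi_n(s),\varphi_n(t)),\ \sup_{f\in\mathcal F_n}|f(s)-f(t)|\Big\},\qquad n\ge0 .
\end{equation}

\smallskip
\noindent\textbf{Step 1:} \emph{on every interval $I$ with $|I|\le\ell_n$, the metric $\sfd_n$ coincides with $\lambda|s-t|$ or with $\sfD_z$ for some $z\in C_0\cup\dots\cup C_n$.}

This is trivial for $n=-1$. Assume that it holds for $n-1$. If $I$ meets no $U_z$ with $z\in C_n$, then $\sfd_n=\sfd_{n-1}$ on $I$ and we are done.

Suppose that $I$ meets $U_z$ with $z\in C_n$, and let $I':=I\cup U_z$. This interval has length at most $\ell_{n-1}=2^{-n}/4$. Every other point of $2^{-n}\zz$ is at distance at least $\frac34 2^{-n}$ from $I'$. By the induction hypothesis and Lemma \ref{l:model}\,\ref{m:local}, we therefore have $\sfd_{n-1}=\lambda|s-t|$ on $I'$. Also, $\varphi_n$ maps $I'$ into itself, and $I'$ meets no $U_{z'}$ with $z'\in C_n\setminus\{z\}$. Comparing \eqref{eq:dn} with \eqref{eq:D}, we find $\sfd_n=\sfD_z$ on $I'$.

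\smallskip
\noindent\textbf{Step 2:} \emph{the limit metric.}

We have just seen that $\sfd_{n-1}=\lambda|s-t|$ on $U_z$ for $z\in C_n$. Hence $\sfd_{n-1}(s,\varphi_n(s))\le\lambda a_n\le2a_n$ for all $s$. The functions in $\mathcal F_n$ have oscillation at most $2a_n$. So \eqref{eq:dn} gives $|\sfd_n-\sfd_{n-1}|\le4a_n$. Consequently $\sfd_n$ converges uniformly to a pseudometric $\sfd=:\sfd_\infty$, and
\begin{equation}\label{eq:tail}
|\sfd_n-\sfd_j|\le4a_j=\eps\ell_{j+1},\qquad -1\le j\le n\le\infty .
\end{equation}

We claim that for every $-1\le n\le\infty$ and every bounded interval $I$ of positive length, there is a model $\sfD^*$ such that
\begin{equation}\label{eq:approx}
|\sfd_n-\sfD^*|\le\eps|I|\qquad\text{on }I\times I .
\end{equation}
Let $j\ge-1$ be minimal with $\ell_{j+1}<|I|$. For each $-1\le i\le j$, the metric $\sfd_i$ coincides with a model on $I$. This is trivial if $i=-1$, and otherwise it follows from Step 1, because $|I|\le\ell_j\le\ell_i$. This proves the claim for $n\le j$. For $n>j$ we use in addition \eqref{eq:tail}.

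Applying \eqref{eq:approx} to the interval between $s$ and $t$, we get
\begin{equation}\label{eq:lower}
\sfd_n(s,t)\ge(\lambda^{-1}-\eps)|s-t|\ge\tfrac12|s-t|,\qquad-1\le n\le\infty .
\end{equation}
In particular, $\sfd$ is a metric.

\smallskip
\noindent\textbf{Step 3:} \emph{verification of the five properties.}

\ref{it:size} The first assertion is \eqref{eq:lower}. If $s<t$ lie in $[i2^{-n},(i+1)2^{-n})$, then $(s,t]$ contains no point of $2^{-n}\zz$. Subdividing $[s,t]$ and using Step 1 and Lemma \ref{l:model}\,\ref{m:bounds}, we obtain $\sfd_n(s,t)\le\lambda|s-t|$. By \eqref{eq:tail}, $\sfd(s,t)\le\lambda2^{-n}+4a_n\le2^{1-n}$.

\ref{it:gap} The point $z=i2^{-n}$ belongs to $C_k$ for some $k\le n$. Let $s<z\le t$. The jump of $\varphi_k$ at $z$ is $2(1-\lambda^{-2})a_k\ge2a_k/m$. So \eqref{eq:dn} and \eqref{eq:lower} give $\sfd_k(s,t)\ge a_k/m$. For $j>k$, the map $\varphi_j$ is strictly increasing and fixes $z$, so it preserves the relation $s<z\le t$. By \eqref{eq:dn} and induction, $\sfd_j(s,t)\ge a_k/m$ for all $j\ge k$. Thus \ref{it:gap} holds with $c=a_0/m$.

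\ref{it:straight} We may assume that $0<\diam_{\sfd}A<\infty$. By \eqref{eq:lower}, $A$ lies in an interval $I$ of length $2\diam_{\sfd}A$. With $\sfD^*$ as in \eqref{eq:approx}, Lemma \ref{l:model}\,\ref{m:straight} gives
\[
|A|\le\diam_{\sfD^*}A\le\diam_{\sfd}A+\eps|I|=(1+2\eps)\diam_{\sfd}A .
\]

\ref{it:ball} Let $t$ be the center of $B$, and apply \eqref{eq:approx} to $I=[t-2r,t+2r]$. The closed $\sfD^*$-ball with center $t$ and radius $(1-4\eps)r$ lies in $I$, and hence in $B$. Now use Lemma \ref{l:model}\,\ref{m:ball}.

\ref{it:flat} With the same $I$ and $\sfD^*$, we have $B\subset I$ by \eqref{eq:lower}. Let $f(s):=s+ga_n\mathbf 1_{[z,\infty)}(s)$ if $\sfD^*=\sfD_z$ with $z\in C_n$, and $f(s):=s$ otherwise. By Lemma \ref{l:model}\,\ref{m:bounds} and \eqref{eq:approx},
\[
\big|\sfd(s,s')-|f(s)-f(s')|\big|\le(\lambda-1+\eps)\,4r,\qquad s,s'\in I .
\]
Then \eqref{eq:excess-f} yields
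\[
\partial B\le12\Big(\frac1{m-1}+\frac1{50m}\Big)r\le\frac{14r}m.\qedhere
\]
\end{proof}

\appendix

\section{Uniformly disconnected spaces}\label{s:app}

Here we prove Proposition \ref{p:ud}. Let $(E,\sfd)$ be as in its statement, and let $K$ be the uniform disconnectedness constant. For $s>0$, the \emph{cost} of a chain is the total length of those steps that are longer than $s$. Let $\rho_s(x,y)$ be the infimum of the costs of chains from $x$ to $y$. Then $\rho_s$ is a pseudometric, $\rho_s\le\sfd$, and $\rho_s(x,y)=0$ if $\sfd(x,y)\le s$.

\begin{lemma}\label{l:chain}
Let $0<\eps\le1/4$ and $L:=Ke^{K/\eps}$. Then $\rho_s\ge(1-\eps)\sfd-Ls$ for all $s>0$.
\end{lemma}

\begin{proof}
Let $x\neq y$. It suffices to consider a chain from $x$ to $y$ of cost $T\le\sfd(x,y)$. Let $\nu(v)$ be the number of its steps that are longer than $v$. Then $\int_s^\infty\nu(v)\,dv\le T\le\sfd(x,y)$. Hence there is $v\in[s,e^{K/\eps}s]$ with $v\nu(v)\le\eps\sfd(x,y)/K$.

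The steps longer than $v$ have total length at most $T$. Removing them leaves $\nu(v)+1$ chains with steps of length at most $v$. Therefore
\[
\sfd(x,y)\le T+(\nu(v)+1)Kv\le T+\eps\sfd(x,y)+Ls.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ud}]
\emph{Pure unrectifiability.} Since $E$ is complete, it suffices to show that $\HH(\gamma(A))=0$ whenever $A\subset\rr$ is compact and $\gamma:A\to E$ is $1$-Lipschitz.

Two points $a<b$ of $A$ can be joined by an increasing chain in $A$ in which every step either has length at most $s$ or spans a component of $[a,b]\setminus A$. So $\rho_s(\gamma(a),\gamma(b))\le|[a,b]\setminus A|$. Applying Lemma \ref{l:chain} and letting $s\to0$, we get
\[
\sfd(\gamma(a),\gamma(b))\le2\,|[a,b]\setminus A| .
\]
Cover $A$ by finitely many disjoint open intervals $I$, with union $U$. Then $\sum_I\diam\gamma(A\cap I)\le2|U\setminus A|$, and this can be made arbitrarily small. Hence $\HH(\gamma(A))=0$.

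\smallskip
\emph{The embedding.} Let $\eps$ and $L$ be as in Lemma \ref{l:chain}. For $j\in\zz$ put $r_j:=2^{-j}$ and $s_j:=\eps r_j/L$, and let $Z_j$ be a maximal $\eps r_j$-separated subset of $E$. By the doubling property, we can color $Z_j$ with $N_0$ colors, where $N_0$ is independent of $j$, so that distinct points of the same color are more than $10r_j$ apart.

For $z\in Z_j$ let
\[
b_{j,z}:=\big(2r_j-\rho_{s_j}(z,\cdot)\big)_+ .
\]
By Lemma \ref{l:chain}, this function vanishes outside $B_{3r_j}(z)$. Let $b_j^i$ be the maximum of the functions $b_{j,z}$ over the points $z$ of color $i$, and $b_j^i:=0$ if there is no such point. Then $b_j^i$ is $1$-Lipschitz, $0\le b_j^i\le2r_j$, and $b_j^i(x)=b_j^i(y)$ if $\sfd(x,y)\le s_j$.

Choose an integer $M\geq 1$ with $2^{-M}\le\eps^2/L$, and a base point $x_0\in E$. For each color $i$ and each residue class $Q\in\zz/M\zz$, define
\[
\Phi_{i,Q}(x):=\sum_{j\in Q}\big(b_j^i(x)-b_j^i(x_0)\big).
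\]
The series converges, because its terms vanish for very negative $j$ and decay geometrically as $j\to\infty$. These functions are the coordinates of a map $\Phi:E\to\ell_\infty^N$ with $N=N_0M$.

Let $x\neq y$ and $\Delta:=\sfd(x,y)$. Given $Q$, let $j$ be its least element with $s_j<\Delta$. The indices of $Q$ below $j$ do not contribute to $\Phi_{i,Q}(x)-\Phi_{i,Q}(y)$. Those above $j$ contribute at most $4\cdot2^{-M}r_j\le4\eps\Delta$. Thus
\begin{equation}\label{eq:one-term}
\big|\Phi_{i,Q}(x)-\Phi_{i,Q}(y)-\big(b_j^i(x)-b_j^i(y)\big)\big|\le4\eps\Delta ,
\end{equation}
and so $\|\Phi(x)-\Phi(y)\|_\infty\le(1+4\eps)\Delta$.

For the lower bound, take $j$ with $\Delta\le r_j<2\Delta$. Then $s_j<\Delta\le s_{j-M}$, so \eqref{eq:one-term} holds for this $j$ and its residue class. Choose $z\in Z_j$ with $\sfd(x,z)\le\eps r_j$, and let $i$ be its color. At both $x$ and $y$ we have $b_j^i=b_{j,z}$. Moreover, $\rho_{s_j}(z,x)\le\eps r_j$, while Lemma \ref{l:chain} gives
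\[
\rho_{s_j}(z,y)\ge(1-\eps)(\Delta-\eps r_j)-\eps r_j\ge\Delta-3\eps r_j .
\]
Hence $b_j^i(x)-b_j^i(y)\ge\Delta-4\eps r_j\ge(1-8\eps)\Delta$. By \eqref{eq:one-term}, $\|\Phi(x)-\Phi(y)\|_\infty\ge(1-12\eps)\Delta$. Since $\eps$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGPP} R.~J. Aliaga, C. Gartland, C. Petitjean and A. Proch\'azka, \emph{Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions}, Trans. Amer. Math. Soc. 375 (2022), 3529--3567.

\bibitem{As} P. Assouad, \emph{Plongements lipschitziens dans $\rr^n$}, Bull. Soc. Math. France 111 (1983), 429--448.

\bibitem{Ba} D. Bate, \emph{Purely unrectifiable metric spaces and perturbations of Lipschitz functions}, Acta Math. 224 (2020), 1--65.

\bibitem{Be1} A.~S. Besicovitch, \emph{On the fundamental geometrical properties of linearly measurable plane sets of points}, Math. Ann. 98 (1928), 422--464.

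\bibitem{Be2} A.~S. Besicovitch, \emph{On the fundamental geometrical properties of linearly measurable plane sets of points (II)}, Math. Ann. 115 (1938), 296--329.

\bibitem{DSe} G. David and S. Semmes, \emph{Fractured fractals and broken dreams}, Oxford University Press, 1997.

\bibitem{DS} G.~C. David and R. Schul, \emph{A sharp necessary condition for rectifiable curves in metric spaces}, Rev. Mat. Iberoam. 37 (2021), 1007--1044.

\bibitem{DGMV} C. De Lellis, F. Glaudo, A. Massaccesi and D. Vittone, \emph{Besicovitch's 1/2 problem and linear programming}, arXiv preprint, 2024.

\bibitem{Di} D.~R. Dickinson, \emph{Study of extreme cases with respect to the densities of irregular linearly measurable plane sets of points}, Math. Ann. 116 (1939), 358--373.

\bibitem{Fa} H.~M. Farag, \emph{Unrectifiable 1-sets with moderate essential flatness satisfy Besicovitch's $\frac12$-conjecture}, Adv. Math. 149 (2000), 89--129.

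\bibitem{FV} K. F\"assler and I.~Y. Violo, \emph{On various Carleson-type geometric lemmas and uniform rectifiability in metric spaces: Part 1}, arXiv preprint, 2023.

\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Ha} I. Hahlomaa, \emph{Menger curvature and Lipschitz parametrizations in metric spaces}, Fund. Math. 185 (2005), 143--169.

\bibitem{HM} S. Har-Peled and M. Mendel, \emph{Fast construction of nets in low-dimensional metrics and their applications}, SIAM J. Comput. 35 (2006), 1148--1184.

\bibitem{Ki} B. Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994), 113--123.

\bibitem{LLR} E. Le Donne, S. Li and T. Rajala, \emph{Ahlfors-regular distances on the Heisenberg group without biLipschitz pieces}, Proc. London Math. Soc. 115 (2017), 348--380.

\bibitem{Ma} P. Mattila, \emph{Rectifiability: a survey}, Cambridge University Press, 2023.

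\bibitem{Me} K. Menger, \emph{Untersuchungen \"uber allgemeine Metrik}, Math. Ann. 100 (1928), 75--163.

\bibitem{PT} D. Preiss and J. Ti\v{s}er, \emph{On Besicovitch's $\frac12$-problem}, J. London Math. Soc. (2) 45 (1992), 279--287.

\end{thebibliography}

\end{document}
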